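\documentclass[a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{OP}{Open Problem}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\renewcommand{\S}{\mathbb S}
\renewcommand{\P}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\bE}{\mathbf E}
\newcommand{\1}{\mathbf 1}
\newcommand{\n}{\mathbf n}
\newcommand{\eps}{\varepsilon}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\av}[1]{\langle #1\rangle}
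\newcommand{\Av}[1]{\Big\langle #1\Big\rangle}

\title[Long-range order for spin-$O(N)$ ferromagnets]{Long-range order in the $3d$ classical Heisenberg model with inhomogeneous or diluted couplings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Fr\"ohlich, Simon and Spencer proved in 1976 that the spin-$O(N)$ model on $\Z^d$, $d\ge3$, is ordered at low temperature. Their argument needs reflection positivity. When $N\ge3$, no correlation inequality is available to carry the conclusion over to other ferromagnetic couplings.

We prove that it holds for all of them. Consider the measure $\exp(\sum J_{xy}\,\sigma_x\cdot\sigma_y)$ on $\S^{N-1}$-valued spins in a cube, where $J_{xy}\ge\beta$ for nearest neighbours and $J_{xy}\geq0$ is otherwise arbitrary. Then
\[
\av{\sigma_x\cdot\sigma_y}\ \ge\ 1-\frac{C(N,d)}{\beta}
\]
for all sites $x,y$. We also prove long-range order on the infinite cluster of Bernoulli percolation for every $p>p_c(\Z^d)$. The critical concentration of the diluted Heisenberg ferromagnet is therefore the percolation threshold.

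Following Garban and de Montgolfier, we regard the model as an $XY$ model whose couplings degenerate on a polar region. Two new ingredients make this work at the isotropic point:
\begin{enumerate}
\item A product inequality, of van den Berg--Kesten type, for the $XY$ model.
\item A deterministic dichotomy: either the polar region can be bypassed, or many of its points can be reached along disjoint networks.
\end{enumerate}
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Context.}
Let $V$ be a finite set and let $J=(J_{xy})$ be nonnegative couplings indexed by the unordered pairs of $V$. The ferromagnetic spin-$O(N)$ model is the probability measure
\begin{equation}\label{e.model}
\mu_J(d\sigma)\propto\exp\Big(\sum_{\{x,y\}}J_{xy}\,\sigma_x\cdot\sigma_y\Big)\prod_{x\in V}d\sigma_x ,\qquad\sigma\in(\S^{N-1})^V,
\end{equation}
where $d\sigma_x$ is uniform on the sphere. The inverse temperature is included in $J$. The cases $N=2$ and $N=3$ are the $XY$ model and the classical Heisenberg model.

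For constant nearest-neighbour couplings on a torus of dimension $d\ge3$, long-range order at low temperature follows from the infrared bound of Fr\"ohlich, Simon and Spencer \cite{FSS}. The method covers the reflection positive interactions \cite{FILS,Biskup}, a class which one generally leaves by changing the coupling on a single edge. One expects that strengthening some bonds of a ferromagnet cannot destroy its order. For $N\le2$ this follows from the inequalities of Griffiths and Ginibre \cite{Ginibre}. For $N\ge3$ Ginibre's argument breaks down \cite{Sylvester}. This leaves a basic question:
\begin{quote}
\emph{Is the Heisenberg ferromagnet in dimension $d\geq3$ ordered at low temperature when its couplings are inhomogeneous, random or diluted?}
\end{quote}

Several proofs of order avoid reflection positivity. Those of Fr\"ohlich--Spencer \cite{FS82} and Kennedy--King \cite{KK} use duality and are restricted to $N=2$. Balaban's renormalization group \cite{Balaban,BOC} treats general $N$, for a translation-invariant model. Garban and Spencer \cite{GS}, building on \cite{AMMSS}, handle non-abelian symmetry groups in the presence of a specific frustrated disorder, that of the Nishimori line. Their result transfers to the ferromagnet when $N=2$. On trees the problem was studied by Pemantle and Steif \cite{PemantleSteif}. As for dilution, order down to the percolation threshold is classical for the Ising model \cite{Georgii,ACCN}. It was obtained for the $XY$ model by Dario and Garban \cite{DG}, and for the Villain model in \cite{DEG}. To our knowledge, the case $N\ge3$ was open even for i.i.d.\ couplings in $[\beta,2\beta]$, and even for percolation with $p$ close to $1$.

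Our starting point is the recent work of Garban and de Montgolfier \cite{GdM}. They multiply the interaction of the vertical components of the spins by a factor $\lambda\in(-1,1)$, and obtain a BKT phase when $d=2$ and planar order when $d\ge3$. Their proof uses no lattice symmetry, but it does use the anisotropy. We show here that their viewpoint also answers the question above, which concerns $\lambda=1$.

\subsection{Main results.}
A \emph{cube} of side $L$ is a translate of $\{0,\dots,L-1\}^d$.

\begin{theorem}\label{th.main}
Let $N\ge2$ and $d\ge3$. There is a constant $C=C(N,d)$ with the following property. Let $\Lambda\subset\Z^d$ be a cube, let $V\supseteq\Lambda$ be a finite set, and let $J$ be nonnegative couplings on $V$ such that $J_{xy}\ge\beta>0$ whenever $x,y$ are nearest neighbours in $\Lambda$. Then
\[
\av{\sigma_x\cdot\sigma_y}_J\ \ge\ 1-\frac C\beta\qquad\text{for all }x,y\in\Lambda .
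\]
\end{theorem}

We assume no upper bound on the couplings, and nothing about their range or their symmetries. Free and periodic boundary conditions are both included. The order $1/\beta$ is the same as in the infrared bound. Constant boundary conditions are also covered, which gives the following.

\begin{corollary}\label{c.gibbs}
Let $J$ be nonnegative couplings on $\Z^d$, $d\ge3$, with $\sum_yJ_{xy}<\infty$ for each $x$ and $J_{xy}\ge\beta$ for nearest neighbours. For every $\n\in\S^{N-1}$ there is an infinite-volume Gibbs measure such that $\av{\sigma_x\cdot\n}\ge1-C(N,d)/\beta$ for all $x$. In particular, the $O(N)$ symmetry is broken when $\beta$ is large.
\end{corollary}

\begin{remark}
The restriction $d\geq3$ is necessary by the Mermin--Wagner theorem. For $d=2$ and $N\ge3$, exponential decay for arbitrary bounded nonnegative nearest-neighbour couplings has recently been announced in \cite{OpenAI}. We make no use of that work.
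\end{remark}

\subsection{The diluted Heisenberg model.}
Let $\omega$ be Bernoulli bond percolation on $\Z^d$ with parameter $p$. Write $\mathcal C_\infty$ for its infinite cluster, $\theta(p)=\P[0\in\mathcal C_\infty]$, and $\Lambda_L=\{-L,\dots,L\}^d$.

\begin{theorem}\label{th.perco}
Let $N\ge2$, $d\ge3$, $p>p_c(\Z^d)$ and $\delta>0$. There are $\beta_0$ and $L_*$ such that the following holds for all $\beta\ge\beta_0$ and $L\geq1$. Let $J$ be random nonnegative couplings on a finite set $V\supseteq\Lambda_{L+L_*}$, with $J_{xy}\ge\beta\omega_{xy}$ on the edges of $\Lambda_{L+L_*}$. Then
\[
\E\Big[\1_{x,y\in\mathcal C_\infty}\big(1-\av{\sigma_x\cdot\sigma_y}_J\big)\Big]\le\delta\qquad\text{for all }x,y\in\Lambda_L .
\]
\end{theorem}

This applies for instance to $J_e=\beta X_e$ at large $\beta$, where the $X_e\ge0$ are i.i.d.\ and $\P[X_e>0]>p_c$. For the diluted model $J=\beta\omega$ on $V=\Lambda_L$, the spontaneous magnetization is
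\[
m^*(\beta,p):=\lim_{h\downarrow0}\ \lim_{L\to\infty}\frac1{h|\Lambda_L|}\,\E\log\Av{\exp\Big(h\sum_{x\in\Lambda_L}\sigma_x^1\Big)}_{\beta\omega}.
\]

\begin{corollary}\label{c.dilute}
Let $N\ge2$ and $d\ge3$. If $p>p_c(\Z^d)$, then $m^*(\beta,p)>0$ for all large $\beta$. If $p<p_c(\Z^d)$, then $m^*(\beta,p)=0$ for all $\beta$.
\end{corollary}

\subsection{Strategy of proof.}
Fix a plane $\Pi\subset\R^N$ and let $r_x$ be the length of the projection of $\sigma_x$ on $\Pi$. Given the components of the spins orthogonal to $\Pi$, the angles in $\Pi$ form an $XY$ model with couplings $J_{xy}r_xr_y$. This observation is old, see \cite{Dunlop,PS,AGS}. The idea we take from \cite{GdM} is to reduce the problem to a deterministic statement about the \emph{polar region}, where $r_x$ is small. If its complement is well connected, one may discard the polar region by monotonicity and use a robust proof of order for the $XY$ model.

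In \cite{GdM} the deterministic statement is that ground states have few polar sites, whatever the boundary condition. This is false at the isotropic point, where a boundary condition at the pole makes the whole ground state polar. On the other hand, we now have a conditional $XY$ model for \emph{every} plane. Fix a direction $\n$ and set
\[
R=\{x:|\sigma_x-\n|\le\tfrac12\},\qquad B=\{x:|\sigma_x-\n|>1\}.
\]
The set $B$ contains the polar region $\{r_x<\frac12\}$ of every plane through $\n$. Suppose that a site of $R$ is joined to a site of $B$ by a three-dimensional network which otherwise avoids $B$. All these $XY$ models are then ordered along the network, and yet at least one of them sees a large angle between its two ends. This is unlikely. So $B$ has to pay for each of its points that can be reached from outside.

Two steps turn this into a proof. First, we show that the costs of disjoint networks multiply, regardless of the other couplings (Proposition \ref{pr.product}). Second, we try to join two given sites by a network avoiding $B$, working from large scales to small ones. If $B$ obstructs the attempt at scale number $j$, we extract from the obstruction $2^j$ disjoint networks from $R$ to $B$. Their endpoints have only $A^{2^j}$ possible positions, for a constant $A$ (Proposition \ref{pr.dicho}). The networks themselves cost no entropy, since they can be chosen after conditioning. A union bound then concludes.

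\subsection{Structure of the article.}
Section \ref{s.XY} deals with the conditional $XY$ models. Section \ref{s.geo} contains the deterministic dichotomy. The two are combined in Section \ref{s.proof} to prove Theorem \ref{th.main}, and Section \ref{s.perco} treats percolation clusters. Appendix \ref{a.XY} recalls the short proofs of the two known facts about the $XY$ model that we use.

\medskip\noindent\textbf{Notations.}
\begin{itemize}
\item \textbf{Expectations.} $\av\cdot_J$ refers to \eqref{e.model} and $\av\cdot^{XY}_J$ to the case $N=2$, with spins $e^{i\theta_x}$. We write $\bE$ for the expectation over auxiliary random paths.
\item \textbf{Paths.} The \emph{support} of a random path $\gamma$ is the set of vertices it visits with positive probability. We denote by $\gamma'$ an independent copy of $\gamma$, and by $|\gamma\cap\gamma'|$ the number of common vertices.
\item \textbf{Constants.} $C,c>0$ depend only on $N$ and $d$, and may vary between occurrences.
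\end{itemize}

\section{A product inequality for the conditional $XY$ models}\label{s.XY}

\subsection{One $XY$ model for each plane.}
Let $\Pi$ be a two-dimensional subspace of $\R^N$ and $\pi$ the orthogonal projection on it. Write $\pi\sigma_x=r_xe^{i\theta_x}$ and $\sigma_x^\perp=\sigma_x-\pi\sigma_x$. Then
\[
\sigma_x\cdot\sigma_y=r_xr_y\cos(\theta_x-\theta_y)+\sigma_x^\perp\cdot\sigma_y^\perp ,
\]
and $r_x$ is a function of $\sigma^\perp_x$. The uniform measure on the sphere is invariant under rotations of $\Pi$. Hence, under $\mu_J$,
\begin{equation}\label{e.cond}
\text{given $\sigma^\perp$, the field $\theta$ is an $XY$ model with couplings $J_{xy}r_xr_y$.}
\end{equation}
For $s,t\in\S^{N-1}$ we measure the disagreement seen in $\Pi$ by
\[
D_\Pi(s,t):=|\pi s|\,|\pi t|-\pi s\cdot\pi t\ \geq 0.
\]
Thus $D_\Pi(\sigma_x,\sigma_y)=r_xr_y(1-\cos(\theta_x-\theta_y))$.

Fix a set $\cN\subset\S^{N-1}$ with $|\cN|\le5^N$ such that each point of the sphere is within distance $\frac12$ of $\cN$. Complete each $\n\in\cN$ to an orthonormal basis $(\n,u_1,\dots,u_{N-1})$, and let $\Pi_{\n,a}$ be the span of $\n$ and $u_a$.

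\begin{lemma}[Some plane sees the disagreement]\label{l.planes}
Let $\n\in\cN$ and $s,t\in\S^{N-1}$ with $s\cdot\n\ge\frac12$. Then
\[
|s-t|^2\le2^{13}N\max_{1\le a\le N-1}D_{\Pi_{\n,a}}(s,t).
\]
\end{lemma}

\begin{proof}
Call $D$ the maximum. The vector $w=(s\cdot\n)t-(t\cdot\n)s$ is orthogonal to $\n$, and $w\cdot u_a$ is the determinant of the projections of $s$ and $t$ on $\Pi_{\n,a}$. Since $\sin^2\phi\le2(1-\cos\phi)$, we get $|w|^2\le2ND$. With $\kappa=(t\cdot\n)/(s\cdot\n)$ this gives $|t-\kappa s|^2\le8ND$. Note also that $\big||\kappa|-1\big|\le|t-\kappa s|$.

If $\kappa\ge0$, it follows that $|t-s|^2\le32ND$. If $\kappa<0$, it follows that $|t+s|^2\le32ND$. In that case, for any of the planes,
\[
D\ge-\pi s\cdot\pi t\ge|\pi s|^2-|s+t|\ge\tfrac14-\sqrt{32ND}.
\]
This forces $D\ge2^{-11}/N$, and we conclude because $|s-t|^2\le4$.
\end{proof}

\subsection{Two known facts.}
We allow $XY$ models on finite multigraphs, the couplings of parallel edges being added. Orient each edge $e=(u,v)$ arbitrarily and put $\nabla_e\theta=\theta_v-\theta_u$. Given angles $\alpha=(\alpha_e)$, the \emph{twisted} model $\av\cdot^{XY}_{J,\alpha}$ has weight $\exp(\sum_eJ_e\cos(\nabla_e\theta-\alpha_e))$ and partition function $Z_J(\alpha)$.

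\begin{lemma}[Messager, Miracle-Sol\'e, Pfister \cite{MMP}]\label{l.MMP}
For all $J\ge0$, all $\alpha$, all vertices $x,y$ and all $\psi\in\R$,
\[
\av{\cos(\theta_y-\theta_x-\psi)}^{XY}_{J,\alpha}\le\av{\cos(\theta_y-\theta_x)}^{XY}_J .
\]
\end{lemma}

Differentiating in $J_e$, one obtains the standard consequence that
\begin{equation}\label{e.mono}
Z_J(\alpha)/Z_J(0)\quad\text{is non-increasing in each coupling }J_e .
\end{equation}

The second fact is a version of the argument of Garban and Spencer \cite{GS}. Its hypothesis is the exponential intersection tail property of \cite{BPP}.

\begin{lemma}\label{l.GS}
Consider the $XY$ model on a finite multigraph with coupling $b>0$ on every edge. Let $\gamma$ be a random self-avoiding path from $x$ to $y$, and let $I$ be the number of edges common to $\gamma$ and $\gamma'$. If $\bE[e^{tI}]\le e$ for some $t\in(0,1]$, then
\[
\av{1-\cos(\theta_x-\theta_y)}^{XY}\le\frac8{tb}.
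\]
\end{lemma}

We will also use the following bounds on a ratio of Bessel functions \cite{Amos}. For $b>0$,
\begin{equation}\label{e.rho}
\rho(b):=\frac{\int_0^{2\pi}\cos\xi\;e^{b\cos\xi}\,d\xi}{\int_0^{2\pi}e^{b\cos\xi}\,d\xi}\quad\text{satisfies}\quad0<\rho(b)<1,\quad1-\rho(b)\le\frac1b .
\end{equation}

\subsection{The costs of disjoint networks multiply.}
The function $\prod_k(1-\cos(\theta_{x_k}-\theta_{y_k}))$ has Fourier coefficients of both signs, so Ginibre's inequality does not compare its expectations for different couplings. We use \eqref{e.mono} instead.

\begin{proposition}[Product inequality]\label{pr.product}
Let $J,J^1,\dots,J^m$ be nonnegative couplings on a finite set $V$, with $J\ge J^1+\dots+J^m$. For any sites $x_k,y_k\in V$,
\[
\Av{\prod_{k=1}^m\big(1-\cos(\theta_{x_k}-\theta_{y_k})\big)}^{XY}_J\le11^m\prod_{k=1}^m\av{1-\cos(\theta_{x_k}-\theta_{y_k})}^{XY}_{J^k}.
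\]
\end{proposition}

\begin{proof}
We drop the superscript $XY$. We may assume $x_k\ne y_k$ for all $k$. Set
\[
\phi_k=\theta_{y_k}-\theta_{x_k},\qquad\delta_k=\av{1-\cos\phi_k}_{J^k}>0,\qquad g_k(\phi)=\exp\Big(-\frac{1-\cos\phi}{\delta_k}\Big).
\]
We claim that for all angles $\alpha_1,\dots,\alpha_m$,
\begin{equation}\label{e.twist}
\frac{\av{\prod_kg_k(\phi_k-\alpha_k)}_J}{\av{\prod_kg_k(\phi_k)}_J}\le\prod_k\frac{\av{g_k(\phi_k-\alpha_k)}_{J^k}}{\av{g_k(\phi_k)}_{J^k}} .
\end{equation}
To see this, consider an $XY$ model on $V\times\{1,\dots,m\}$. Layer $k$ carries the couplings $J^k$, and one extra edge from $(x_k,k)$ to $(y_k,k)$ with coupling $1/\delta_k$ and twist $\alpha_k$. For each $v\in V$ and $k<m$, join $(v,k)$ to $(v,k+1)$ with coupling $T\geq0$. Only the extra edges are twisted. When $T=0$, the ratio $Z(\alpha)/Z(0)$ is the right side of \eqref{e.twist}. As $T\to\infty$ the layers become identified, and the ratio tends to the left side with $\sum_kJ^k$ in place of $J$. By \eqref{e.mono} the ratio does not increase with $T$, nor when $\sum_kJ^k$ is then raised to $J$. This proves \eqref{e.twist}.

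The denominator on the left of \eqref{e.twist} is at most $1$. Each denominator on the right is at least $e^{-1}$ by Jensen's inequality. Therefore
\[
\Av{\prod_kg_k(\phi_k-\alpha_k)}_J\le e^m\prod_k\av{g_k(\phi_k-\alpha_k)}_{J^k}.
\]
Multiply by $\prod_k(1-\cos\alpha_k)/\int_0^{2\pi} g_k$ and integrate over $\alpha\in[0,2\pi)^m$. With $\rho_k=\rho(1/\delta_k)$ we find
\[
\Av{\prod_k(1-\rho_k\cos\phi_k)}_J\le e^m\prod_k\av{1-\rho_k\cos\phi_k}_{J^k}.
\]
Now $1-\rho_k\cos\phi_k=(1-\rho_k)+\rho_k(1-\cos\phi_k)$. This is at least $\frac12(1-\cos\phi_k)$, and its mean under $\av\cdot_{J^k}$ is at most $2\delta_k$ by \eqref{e.rho}. The result follows since $4e<11$.
\end{proof}

Taking each network to be a single edge gives a first estimate on the spin-$O(N)$ model.

\begin{corollary}\label{c.edges}
Let $F$ be a nonempty set of pairs $uv$ with $J_{uv}\ge\beta$. Then $\av{|\sigma_u-\sigma_v|^2}_J\le C/\beta$ for each $uv\in F$, and for $\eta>0$,
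\[
\mu_J\big[\,|\sigma_u-\sigma_v|\ge\eta\text{ for all }uv\in F\,\big]\le\big(C(\beta\eta^2)^{-c}\big)^{|F|}.
\]
\end{corollary}

\begin{proof}
Fix a plane $\Pi$ and $F'\subseteq F$. Condition on $\sigma^\perp$ and apply Proposition \ref{pr.product}, each $J^k$ being one edge $uv\in F'$ with coupling $\beta r_ur_v$. By \eqref{e.rho},
\[
\Av{\prod_{uv\in F'}D_\Pi(\sigma_u,\sigma_v)}_J\le(11/\beta)^{|F'|}.
\]
There are at most $P:=N5^N$ planes $\Pi_{\n,a}$. By Lemma \ref{l.planes}, $|\sigma_u-\sigma_v|^2\le CD_\Pi(\sigma_u,\sigma_v)$ for at least one of them. This gives the first bound. On the event in the second bound, there are a plane $\Pi$ and a set $F'$ of $\lceil|F|/P\rceil$ pairs on which $D_\Pi\ge\eta^2/C$. By Markov's inequality, this has probability at most $P2^{|F|}(C/\beta\eta^2)^{\lceil|F|/P\rceil}$. The second bound follows with $c=1/P$.
\end{proof}

\section{The polar region is either bypassed or exposed}\label{s.geo}

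No spins appear in this section, and we work in $\Z^3$. Fix the constants
\begin{equation}\label{e.const}
\ell:=2304+5^N,\qquad\bar\ell_j:=\ell^2(j+1)^2,\qquad\tau:=\Big(1+8\sum_{j\ge1}2^{-j}\bar\ell_j^{\,3}\Big)^{-1}.
\end{equation}

\begin{definition}[Links]\label{d.link}
Let $\Lambda\subset\Z^3$ be a cube and $G\subseteq\Lambda$. A \emph{link from $x$ to $y$ through $G$} is a random self-avoiding nearest-neighbour path $\gamma$ in $\Lambda$ from $x$ to $y$, with support in $G\cup\{y\}$, such that
\[
\bE\big[e^{\tau|\gamma\cap\gamma'|}\big]\le e .
\]
A list of pairs $(x_k,y_k)_{k\le m}$ is \emph{disjointly linked through $G$} if there are links from $x_k$ to $y_k$ through $G$ whose supports are pairwise disjoint.
\end{definition}

Being disjointly linked is a deterministic property of $G$. It is increasing in $G$ and it passes to sublists.

Call a cube $\Lambda$ \emph{regular} if its side is $\ell_1\cdots\ell_n$ for some $n\geq1$ and some integers with $\ell j\le\ell_j\le\bar\ell_j$. We fix such a cube and such integers. For $0\le j\le n$, tile $\Lambda$ by cubes of side $\ell_1\cdots\ell_j$, called \emph{$j$-boxes}. The $0$-boxes are the sites, and $\Lambda$ is the only $n$-box. Two $j$-boxes are \emph{adjacent} if they share a face. For $j\geq1$, a $j$-box contains $\ell_j^3$ boxes of level $j-1$, its \emph{children}. The position of a child in its parent is given by three \emph{local coordinates} in $\{0,\dots,\ell_j-1\}$.

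\begin{definition}[Rich and poor boxes]
Let $S\subseteq\Lambda$. A site is \emph{$S$-rich} if it belongs to $S$. For $j\ge1$, a $j$-box is \emph{$S$-rich} if at least two of its children are. A box which is not $S$-rich is \emph{$S$-poor}. A site $x$ is \emph{$S$-typical} if, for every $0\le j\le n$, the $j$-box containing $x$ is $S$-rich.
\end{definition}

\begin{proposition}[Dichotomy]\label{pr.dicho}
There is $A=A(N)\geq1$ such that the following holds for every regular cube $\Lambda$ and all $x,y\in\Lambda$. There are families $\cF_0,\dots,\cF_n$, where $\cF_j$ consists of at most $A^{2^j}$ lists of $2^j$ pairs of sites, such that whenever $R,B\subseteq\Lambda$ and $x$ is $R$-typical, at least one of the following occurs:
\begin{enumerate}
\item[(a)] there is a link from $x$ to $y$ through $\Lambda\setminus B$;
\item[(b)] for some $j$, some list in $\cF_j$ has all its pairs in $R\times B$ and is disjointly linked through $\Lambda\setminus B$.
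\end{enumerate}
\end{proposition}

The families $\cF_j$ do not depend on $R$ or $B$. Counting binary trees of boxes, as we do to bound their size, is a familiar device in strongly correlated percolation \cite{RS,Rath}. We first show that typical sites are plentiful, and then prove the proposition in two further steps.

\subsection{Step 1. Most sites are typical.}

\begin{lemma}\label{l.typical}
Partition $\Lambda$ into at most $5^N$ classes. Then at least half of the sites are typical for their own class.
\end{lemma}

\begin{proof}
Let $S$ be a class. An $S$-poor box has at most one $S$-rich child. By induction, the density of $S$ in an $S$-poor $j$-box is at most $\sum_{1\le i\le j}\ell_i^{-3}\le2\ell^{-3}$. Each site of $S$ which is not $S$-typical lies in a maximal $S$-poor box, and these boxes are disjoint. So there are at most $2\ell^{-3}|\Lambda|$ such sites. Sum over the classes and use $\ell^3\ge4\cdot5^N$.
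\end{proof}

\subsection{Step 2. Refining and splitting a pipe.}
Fix $B\subseteq\Lambda$. In this step, rich and poor refer to $B$.

A \emph{$j$-pipe} is a random self-avoiding path $\gamma=(Q_0,\dots,Q_k)$ of adjacent $j$-boxes in which every box except possibly the last is poor, and which is of one of two kinds:
\begin{itemize}
\item \emph{short}: $\gamma$ is deterministic and $k\le1$;
\item \emph{long}: $k\ge2$ almost surely, and the boxes $Q_0,Q_1,Q_{k-1},Q_k$ are deterministic. The length $k$ may be random.
\end{itemize}
Every deterministic path is short or long. With $\tau_j:=2^{-j}\tau$, the \emph{overlap} of a $j$-pipe is
\[
\cO(\gamma):=\log\bE\big[e^{\tau_j|\gamma\cap\gamma'|}\big]\ \geq0,
\]
where $|\gamma\cap\gamma'|$ counts common $j$-boxes.

\begin{lemma}\label{l.refine}
Let $j\ge1$, let $\gamma=(Q_0,\dots,Q_k)$ be a $j$-pipe, and let $\nu\in\{1,2\}$. Let $\mathsf S$ be a set of $\nu$ children of $Q_0$, and $\mathsf T$ a set of $\nu$ children of $Q_k$. Then there are $\nu$ pipes of level $j-1$ such that:
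\begin{enumerate}
\item their supports are disjoint, and consist of children of boxes in the support of $\gamma$;
\item each starts in $\mathsf S$, and ends at a child of $Q_0$ or of $Q_k$ which is rich or belongs to $\mathsf T$;
\item each has overlap at most $\cO(\gamma)+4\tau_{j-1}\ell_j^3$.
\end{enumerate}
\end{lemma}

\begin{proof}
The children of one box, or of two adjacent boxes, form a $2$-connected graph. By Menger's theorem, any two sets of $\nu$ vertices of such a graph are joined by $\nu$ disjoint paths. A path may consist of a single vertex.

If $\gamma$ is short, join $\mathsf S$ to $\mathsf T$ in this way inside $Q_0\cup Q_k$, and stop each path at its first rich box, if there is one. We obtain deterministic paths with at most $2\ell_j^3$ boxes, and (1)--(3) hold. From now on $\gamma$ is long.

\smallskip\noindent\emph{Lanes.}
Let $w\in\{1,\dots,\nu\}$, let $Q$ be a poor $j$-box, and fix one of the three directions. A value in $\{0,\dots,\ell_j-1\}$ is \emph{$w$-admissible for $Q$} in this direction if
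\begin{itemize}
\item it has the same parity as $w$, and
\item it is not the local coordinate, in this direction, of a rich child of a poor box equal or adjacent to $Q$.
\end{itemize}
A poor box has at most one rich child. Hence there are at least $(\ell_j-1)/2-7\ge\ell_j/4$ admissible values.

Fix a child $c_w$ of $Q_1$ touching $Q_0$, whose two local coordinates parallel to the common face are $w$-admissible for $Q_1$. Let $\hat c_w$ be the child of $Q_0$ adjacent to it. In the same way, fix a child $d_w$ of $Q_{k-1}$ touching $Q_k$, and let $\hat d_w$ be the adjacent child of $Q_k$. These choices are deterministic. By parity, $\hat c_1\ne\hat c_2$ and $\hat d_1\ne\hat d_2$ when $\nu=2$.

Given $\gamma$, choose for each $1\le i\le k-1$ a random child $H_i$ of $Q_i$. All local coordinates of all the $H_i$ are independent, and each is uniform among the $w$-admissible values. Define a walk $W_w$ through
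\[
c_w,\ H_1,\ H_2,\ \dots,\ H_{k-1},\ d_w
\]
by joining consecutive terms with three straight segments, one in each direction. From $c_w$ to $H_1$, the direction perpendicular to the face comes first. From $H_{k-1}$ to $d_w$ it comes last. From $H_i$ to $H_{i+1}$ we use the order $1,2,3$, and this part of the walk stays in $Q_i\cup Q_{i+1}$.

Consider a box on one of these segments. The two local coordinates which are constant along the segment are $w$-admissible for its parent, or for a poor box adjacent to its parent. The parent itself is poor. This has two consequences:
\begin{equation}\label{e.lane}
\begin{gathered}
\text{every box of $W_w$ is poor,}\\
\text{and at least two of its local coordinates have the parity of $w$.}
\end{gathered}
\end{equation}

\smallskip\noindent\emph{The new pipes.}
Fix $\nu$ disjoint paths from $\mathsf S$ to $\{\hat c_w\}_w$ inside $Q_0$, and $\nu$ disjoint paths from $\{\hat d_w\}_w$ to $\mathsf T$ inside $Q_k$. Concatenate the path ending at $\hat c_w$, the loop-erasure of $W_w$, and the path starting at $\hat d_w$. The result is self-avoiding. Stop it at its first rich box, if there is one, and call it $\gamma_w$.

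By \eqref{e.lane}, the stop can only occur in the deterministic parts inside $Q_0$ or $Q_k$. If it occurs in $Q_0$, then $\gamma_w$ is deterministic. Otherwise $\gamma_w$ is deterministic up to $c_w$ and from $d_w$ onwards, so it is long. Thus $\gamma_w$ is a pipe, and (2) holds. The supports of $\gamma_1$ and $\gamma_2$ are disjoint inside $Q_0$ and $Q_k$ by construction. They are disjoint elsewhere by \eqref{e.lane}, since three coordinates cannot include two even and two odd ones. This proves (1).

\smallskip\noindent\emph{The overlap.}
Let $(\gamma',\gamma_w')$ be an independent copy of $(\gamma,\gamma_w)$, and condition on $\gamma$, $\gamma'$ and $\gamma_w'$. For $2\le i\le k-2$, let $X_i$ be the number of children of $Q_i$ lying on both $W_w$ and $\gamma'_w$. Then
\[
|\gamma_w\cap\gamma_w'|\le4\ell_j^3+\sum_{i=2}^{k-2}X_i .
\]
We have $X_i=0$ unless $Q_i\in\gamma'$. If $Q_i\in\gamma'$, it is not among the first two or last two boxes of $\gamma'$, since these are the same as for $\gamma$. So the part of $\gamma'_w$ inside $Q_i$ is covered by six segments, and has at most $6\ell_j$ boxes. The part of $W_w$ inside $Q_i$ is also covered by six segments. Each of them has two independent constant coordinates, so it contains a given child with probability at most $(4/\ell_j)^2$. Hence $X_i\le6\ell_j$, and the conditional mean of $X_i$ is at most
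\[
6\ell_j\cdot6\cdot16\,\ell_j^{-2}=576/\ell_j\le1/4 .
\]
The variable $X_i$ depends only on $H_{i-1},H_i,H_{i+1}$. So the $X_i$ with $i$ in a given residue class modulo $3$ are conditionally independent. By \eqref{e.const} we have $4\tau_{j-1}\ell_j^3\le1$, and therefore $3\tau_{j-1}X_i\le1$. H\"older's inequality and the bound $e^z\le1+2z$ on $[0,1]$ now give, conditionally,
\[
\bE\big[e^{\tau_{j-1}\sum_iX_i}\big]\le\prod_i\bE\big[e^{3\tau_{j-1}X_i}\big]^{1/3}\le\big(1+\tfrac32\tau_{j-1}\big)^{|\gamma\cap\gamma'|/3}\le e^{\tau_j|\gamma\cap\gamma'|}.
\]
Taking the expectation proves (3).
\end{proof}

\begin{remark}
This is where three dimensions are needed. In the plane the two lanes would cross, and the mean of $X_i$ would not be small.
\end{remark}

\subsection{Step 3. Conclusion.}

\begin{proof}[Proof of Proposition \ref{pr.dicho}]
We start from the $n$-pipe made of the single box $\Lambda$, and apply Lemma \ref{l.refine} repeatedly. By \eqref{e.const}, any $0$-pipe obtained in this way has overlap at most
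\[
\tau_n+\sum_{j=1}^n4\tau_{j-1}\ell_j^3\le1 .
\]
It is therefore a link through $\Lambda\setminus B$.

Write $Q_j(x)$ for the $j$-box containing $x$. Suppose that the current pipe goes from $Q_j(x)$ to $Q_j(y)$, that its last box is $B$-poor, and that $j\ge1$. Apply the lemma with $\nu=1$, $\mathsf S=\{Q_{j-1}(x)\}$ and $\mathsf T=\{Q_{j-1}(y)\}$. The new pipe starts at $Q_{j-1}(x)$, and ends at $Q_{j-1}(y)$ unless its last box is $B$-rich. If the last box is never $B$-rich, we arrive at a $0$-pipe from $x$ to $y$, and (a) holds.

Otherwise, we stop at the first level $j$ where the last box is $B$-rich. That box is $\Lambda$ if $j=n$, and it is a child of $Q_{j+1}(x)$ or $Q_{j+1}(y)$ if $j<n$. The first box is $Q_j(x)$, which is $R$-rich because $x$ is $R$-typical.

From this level on we split. Given an $i$-pipe from an $R$-rich box to a $B$-rich box, with $i\geq1$, apply the lemma with $\nu=2$. We take for $\mathsf S$ two $R$-rich children of the first box, and for $\mathsf T$ two $B$-rich children of the last. This gives two $(i-1)$-pipes with disjoint supports, each going from an $R$-rich box to a $B$-rich box. After $j$ rounds we have $2^j$ links from $R$ to $B$. Their supports are pairwise disjoint by item (1).

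Let $\cF_j$ be the set of all lists of endpoints which arise in this way from level $j$, as $R$ and $B$ vary. There are at most $2\bar\ell_{j+1}^{\,3}$ possibilities for the ends of the $j$-pipe. There are $2^{j-i}$ pipes of level $i$. When one of them is split, the four new end boxes are children of its two end boxes. Hence
\[
\log|\cF_j|\le\log(2\bar\ell_{j+1}^{\,3})+4\sum_{i=1}^j2^{j-i}\log(2\bar\ell_i^{\,3})\le2^j\log A
\]
for some $A=A(N)$.
\end{proof}

\section{Proof of Theorem \ref{th.main}}\label{s.proof}

\subsection{A criterion for long-range order.}
We state the union bound in a form which allows a random set $\cD$ of defects. This set is empty in the proof of Theorem \ref{th.main}, and will be used in Section \ref{s.perco}.

Let $\Lambda\subset\Z^3$ be a cube. Let $(s_z)_{z\in\Lambda}$ be a random $\S^{N-1}$-valued field and $\cD\subseteq\Lambda$ a random set, defined on the same probability space. Given a plane $\Pi$ and a deterministic list $(x_k,y_k)_{k\le m}$, let $\cL_\Pi$ be the event that no $y_k$ lies in $\cD$ and that the list is disjointly linked through
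\[
G_\Pi:=\{z\in\Lambda\setminus\cD:|\pi s_z|\ge\tfrac12\}.
\]

\begin{proposition}\label{pr.criterion}
Suppose that for some $\eps>0$:
\begin{enumerate}
\item[(i)] $\P[S\subseteq\cD]\le\eps^{|S|}$ for every $S\subseteq\Lambda$;
\item[(ii)] $\E\big[\1_{\cL_\Pi}\prod_{k=1}^mD_\Pi(s_{x_k},s_{y_k})\big]\le\eps^m$ for every plane $\Pi$ and every list $(x_k,y_k)_{k\le m}$.
\end{enumerate}
Then $\E|s_x-s_y|^2\le C\eps$ for all $x,y\in\Lambda$, where $C$ depends only on $N$.
\end{proposition}

\begin{proof}
Assume first that $\Lambda$ is regular. For $\n\in\cN$, let $R_\n$ be the set of sites $z$ such that $\n$ is the point of $\cN$ closest to $s_z$, with ties broken by a fixed rule. These sets partition $\Lambda$. Call a site \emph{typical} if it is typical for its class. Put
\[
B_\n:=\cD\cup\{z:|s_z-\n|>1\}.
\]
Since $|s-\n|\le1$ means $s\cdot\n\ge\frac12$, we have $\Lambda\setminus B_\n\subseteq G_\Pi$ for each plane $\Pi=\Pi_{\n,a}$.

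Fix $x,y$ and $\n$. Let $E_{\rm a}$ be the event that $x\in R_\n$ and that alternative (a) of Proposition \ref{pr.dicho} holds for $(R_\n,B_\n)$. Let $E_{\rm b}$ be the event that alternative (b) holds. By Lemma \ref{l.planes} and the hypotheses with $m=1$,
\begin{equation}\label{e.caseA}
\E\big[\1_{E_{\rm a}}|s_x-s_y|^2\big]\le4\,\P[y\in\cD]+2^{13}N^2\eps\le C\eps .
\end{equation}

To bound $\P[E_{\rm b}]$, fix a list $(x_k,y_k)_{k\le m}$ in $\cF_j$, with $m=2^j$, and suppose that it realizes (b). The sites $y_k$ are then distinct. For each $k$, either $y_k\in\cD$, or $y_k\notin\cD$ and $|s_{x_k}-s_{y_k}|\ge\frac12$. In the second case, Lemma \ref{l.planes} gives an index $a\le N-1$ such that
\[
D_{\Pi_{\n,a}}(s_{x_k},s_{y_k})\ge c_0:=2^{-15}/N .
\]
This sorts the pairs into $N$ types, so some $q=\lceil m/N\rceil$ pairs have the same type. For a given type and a given sublist of $q$ pairs, this has probability at most $(\eps/c_0)^q$, by (i) or by (ii) and Markov's inequality. There are at most $N2^m$ choices of type and sublist, and at most $A^m$ lists. With $C_1:=(2A)^N/c_0$ we obtain
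\begin{equation}\label{e.caseB}
\P[E_{\rm b}]\le N\sum_{m\ge1}(2A)^m(\eps/c_0)^{\lceil m/N\rceil}\le N^2\sum_{q\ge1}(C_1\eps)^q\le C\eps ,
\end{equation}
provided $C_1\eps\le\frac12$. If $C_1\eps>\frac12$, the proposition is trivial.

If $x$ is typical, then $E_{\rm a}\cup E_{\rm b}$ occurs for some $\n$, by Proposition \ref{pr.dicho}. Summing \eqref{e.caseA} and \eqref{e.caseB} over $\n$ gives
\[
\E\big[\1_{x\text{ typical}}\,|s_x-s_y|^2\big]\le C\eps\qquad\text{for all }x,y\in\Lambda.
\]
By Lemma \ref{l.typical}, at least half of the sites are typical in every configuration. Hence, for $y,y'\in\Lambda$,
\[
|s_y-s_{y'}|^2\le\frac4{|\Lambda|}\sum_{x\in\Lambda}\1_{x\text{ typical}}\big(|s_x-s_y|^2+|s_x-s_{y'}|^2\big).
\]
Taking the expectation settles the case of regular cubes.

Now let $\Lambda$ have any side $L\ge\ell$. Let $n$ be maximal such that $\ell^nn!\le L$. Take $\ell_j=\ell j$ for $j<n$ and $\ell_n=\lfloor L/(\ell_1\cdots\ell_{n-1})\rfloor$. Then $\ell n\le\ell_n\le\bar\ell_n$ and $L/2<\ell_1\cdots\ell_n\le L$. The eight regular cubes of this side placed in the corners of $\Lambda$ cover $\Lambda$ and have a common site. The hypotheses pass to subcubes, so the triangle inequality concludes.

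Finally let $L<\ell$. If $x,y$ are neighbours and $x\in R_\n\setminus\cD$, the edge $xy$ is itself a link through $\Lambda\setminus B_\n$, because $2\tau\le1$. The bound \eqref{e.caseA} did not use regularity. Together with (i), it gives $\E|s_x-s_y|^2\le C\eps$. Any two sites are joined by fewer than $3\ell$ edges, which finishes the proof.
\end{proof}

\subsection{Checking the criterion.}

\begin{proof}[Proof of Theorem \ref{th.main}]
Let $d=3$. We apply Proposition \ref{pr.criterion} with $s_z=\sigma_z$ and $\cD=\emptyset$. Only (ii) needs proof.

Fix $\Pi$ and a list, and condition on $\sigma^\perp$. The event $\cL_\Pi$ depends only on the set $\{z:r_z\ge\frac12\}$, so it is determined by the conditioning. Suppose that it occurs, and choose the links as a function of this set. We may assume that all $r_{y_k}$ are positive, since otherwise the product in (ii) vanishes.

Let $J^k$ be equal to $b_k:=\beta r_{y_k}/4$ on the nearest-neighbour edges with both ends in the support of the $k$-th link, and to $0$ elsewhere. Every site of this support other than $y_k$ has $r_z\ge\frac12$, and the supports are disjoint. Hence $\sum_kJ^k_{uv}\le J_{uv}r_ur_v$ for all $u,v$. By \eqref{e.cond}, Proposition \ref{pr.product} and Lemma \ref{l.GS} with $t=\tau$,
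\[
\Av{\prod_{k=1}^mD_\Pi(\sigma_{x_k},\sigma_{y_k})\ \Big|\ \sigma^\perp}_J\le\prod_{k=1}^m\Big(11\,r_{y_k}\,\frac8{\tau b_k}\Big)=\Big(\frac{352}{\tau\beta}\Big)^m .
\]
So (ii) holds with $\eps=352/(\tau\beta)$, and $\av{|\sigma_x-\sigma_y|^2}_J\le C/\beta$. This is the claim, as $|\sigma_x-\sigma_y|^2=2-2\sigma_x\cdot\sigma_y$.

If $d>3$, two sites of $\Lambda$ which differ in one coordinate lie in a common three-dimensional slice of $\Lambda$. The case $d=3$ applies to this slice, with the same $V$ and $J$. We go from $x$ to $y$ in $d$ such steps and use the triangle inequality in $L^2(\mu_J)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c.gibbs}]
Let $V=\Lambda_L\cup\{\mathfrak g\}$, with $J_{x\mathfrak g}=\sum_{y\notin\Lambda_L}J_{xy}$. By rotation invariance, the mean of $\sigma_x\cdot\n$ with constant boundary condition $\n$ equals $\av{\sigma_x\cdot\sigma_{\mathfrak g}}_J$. A corner $y$ of $\Lambda_L$ has $J_{y\mathfrak g}\ge\beta$. Theorem \ref{th.main} for the pair $(x,y)$ and Corollary \ref{c.edges} for the pair $(y,\mathfrak g)$ give $\av{|\sigma_x-\sigma_{\mathfrak g}|^2}_J\le C/\beta$. Any subsequential limit as $L\to\infty$ is a Gibbs measure with the required property.
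\end{proof}

\section{Extension to percolation clusters and other graphs}\label{s.perco}

\subsection{A coarse-grained version of Theorem \ref{th.main}.}
Let $\Lambda\subset\Z^3$ be a cube, let $V$ be a finite set, and let $K\ge1$ be an integer. A \emph{$(K,\beta)$-environment} consists of nonnegative couplings $J$ on $V$, a map $v:\Lambda\to V$, a set $\cD_0\subseteq\Lambda$ of bad sites, and graphs $(\Gamma_z)_{z\in\Lambda\setminus\cD_0}$ with vertices in $V$, such that:
\begin{itemize}
\item $\Gamma_z$ is connected, contains $v(z)$, and has at most $K$ vertices;
\item every edge of $\Gamma_z$ has coupling at least $\beta$, and belongs to at most $K$ of these graphs;
\item $\Gamma_z$ and $\Gamma_{z'}$ share a vertex whenever $z,z'\notin\cD_0$ are neighbours.
\end{itemize}

\begin{proposition}\label{pr.blocks}
For $K\ge1$ and $q\in(0,1)$ there is $\beta_1=\beta_1(N,K,q)$ such that the following holds for $\beta\ge\beta_1$. If a random $(K,\beta)$-environment satisfies $\P[S\subseteq\cD_0]\le q^{|S|}$ for all $S\subseteq\Lambda$, then
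\[
\E\av{|\sigma_{v(x)}-\sigma_{v(y)}|^2}_J\le C\sqrt q\qquad\text{for all }x,y\in\Lambda,
\]
where $C$ depends only on $N$.
\end{proposition}

\begin{proof}
Sample the environment, and then $\sigma$ according to $\mu_J$. Let $s_z=\sigma_{v(z)}$. Let $\cD_1$ be the set of $z\notin\cD_0$ such that the two spins on some edge of $\Gamma_z$ are at distance at least $1/(8K)$. We check the hypotheses of Proposition \ref{pr.criterion} with $\cD=\cD_0\cup\cD_1$ and $\eps=2\sqrt q$.

\smallskip\noindent\emph{Hypothesis (i).}
If $S\subseteq\cD_1$, we may select one such edge in $\Gamma_z$ for each $z\in S$. There are at most $K^{2|S|}$ selections, and each contains at least $|S|/K$ distinct edges. By Corollary \ref{c.edges}, applied given the environment, $\P[S\subseteq\cD_1]\le q^{|S|}$ once $\beta$ is large in terms of $N,K,q$. If $S\subseteq\cD$, then $S$ splits into a subset of $\cD_0$ and a subset of $\cD_1$, one of which has size at least $|S|/2$. So $\P[S\subseteq\cD]\le2^{|S|}q^{|S|/2}$.

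\smallskip\noindent\emph{Hypothesis (ii).}
We may assume $x_k\ne y_k$ for all $k$. If $z\notin\cD$, any two spins of $\Gamma_z$ are within distance $\frac18$. So $r\ge\frac38$ on $\Gamma_z$ when $z\in G_\Pi$. On $\cL_\Pi$, each $y_k$ lies outside $\cD$ and has a neighbour in $G_\Pi$, so $r\ge\frac14$ on $\Gamma_{y_k}$. Thus $\cL_\Pi$ implies that the pairs are joined by links with disjoint supports contained in
\[
\{z\notin\cD_0:\ r\ge\tfrac14\text{ on }\Gamma_z\}.
\]
This last event is determined by the environment and $\sigma^\perp$. Condition on these, suppose that the event occurs, and fix such links.

Let $M_k$ be the multigraph on $V$ which contains, for each $z$ in the support of the $k$-th link, a separate copy of each edge of $\Gamma_z$. Give every copy the coupling $b=\beta/(16K)$. An edge has at most $K$ copies in total, and its conditional coupling is at least $\beta/16$. So Proposition \ref{pr.product} applies to $M_1,\dots,M_m$.

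A realization $\gamma$ of the $k$-th link yields a walk in $M_k$ from $v(x_k)$ to $v(y_k)$: cross the graphs $\Gamma_z$, $z\in\gamma$, one after the other, using in each its own copies of the edges. Erase the loops. The resulting path uses fewer than $K$ of the copies belonging to any one $z\in\gamma$. So two independent such paths share at most $K|\gamma\cap\gamma'|$ edges of $M_k$, and Lemma \ref{l.GS} applies with $t=\tau/K$. The expectation in (ii) is therefore at most $(1408K^2/\tau\beta)^m$. This is at most $\eps^m$ for large $\beta$.
\end{proof}

\begin{remark}
With $\cD_0=\emptyset$, Proposition \ref{pr.blocks} gives long-range order on every connected, locally finite, $\Z^3$-periodic graph, such as the face-centred cubic or diamond lattice. One takes for $\Gamma_z$ the translates of a finite connected subgraph which meets its six neighbouring translates.
\end{remark}

\subsection{Proof of Theorem \ref{th.perco}.}
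For an integer $b\geq2$ and $z\in\Z^d$, consider the block $bz+\Lambda_b$. Call it \emph{good} if the restriction of $\omega$ to the block has a cluster joining each pair of opposite faces, and no other cluster of $\ell^\infty$-diameter at least $b/2$. For $p>p_c(\Z^d)$, the probability $q_b$ that a block is not good tends to $0$ as $b\to\infty$; see \cite{Pisztora,PP} and \cite[Section 7.4]{Grimmett}.

If the block of $z$ is good, let $\Gamma_z$ be its large cluster and $v(z)$ the first vertex of $\Gamma_z$ in lexicographic order. Otherwise declare $z$ bad and set $v(z)=bz$. If $z,z'$ are good neighbours, $\Gamma_z$ contains a path of diameter at least $b$ inside the intersection of the two blocks. So $\Gamma_z$ meets $\Gamma_{z'}$.

Let $L'=\lceil L/b\rceil$ and $L_*=2b$. The blocks indexed by $\Lambda_{L'}$ lie in $\Lambda_{L+L_*}$. Each three-dimensional slice of $\Lambda_{L'}$ thus carries a $(K,\beta)$-environment with $K=(2b+1)^d$. Blocks whose indices are distinct and congruent modulo $3$ are disjoint. So the hypothesis of Proposition \ref{pr.blocks} holds for any $q\ge q_b^{1/27}$. Changing one coordinate at a time, we get for $\beta\ge\beta_1(N,K,q)$ and all $z,z'\in\Lambda_{L'}$,
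\[
\E\av{|\sigma_{v(z)}-\sigma_{v(z')}|^2}_J\le C\sqrt q .
\]
Given $x\in\Lambda_L$, choose $z\in\Lambda_{L'}$ with $\|x-bz\|_\infty\le b/2$. If $x\in\mathcal C_\infty$ and the block of $z$ is good, then $x\in\Gamma_z$. Corollary \ref{c.edges} along a path in $\Gamma_z$ then gives $\av{|\sigma_x-\sigma_{v(z)}|^2}_J\le CK^2/\beta$. Treating $y$ in the same way,
\[
\E\big[\1_{x,y\in\mathcal C_\infty}\av{|\sigma_x-\sigma_y|^2}_J\big]\le8q_b+C\sqrt q+CK^2/\beta .
\]
Choose $q$ small, then $b$ large, and then $\beta_0$ large. \qed

\begin{proof}[Proof of Corollary \ref{c.dilute}]
Let $p>p_c$ and $M=\sum_{x\in\Lambda_L}\sigma_x$. Two-point functions are nonnegative, as one sees by expanding the exponential in \eqref{e.model}. Theorem \ref{th.perco} with $\delta=\theta(p)^2/2$ and Harris' inequality thus give
\[
\E\av{|M|^2}_{\beta\omega}\ge\tfrac12\theta(p)^2|\Lambda_{L-L_*}|^2\qquad\text{for }\beta\geq\beta_0 .
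\]
Given $|M|$, the direction of $M$ is uniform. By Jensen's inequality and $|M|\le|\Lambda_L|$,
\[
\av{e^{hM^1}}_{\beta\omega}\ge c\,\av{e^{h|M|/2}}_{\beta\omega}\ge c\exp\Big(\frac{h\av{|M|^2}_{\beta\omega}}{2|\Lambda_L|}\Big).
\]
Hence $m^*(\beta,p)\ge\theta(p)^2/4$.

For the converse, note that the total spins of distinct clusters are independent and symmetric. A cluster of size $k$ contributes at most $\log\cosh(hk)\le hk\min(1,hk)$ to $\log\av{e^{hM^1}}_{\beta\omega}$. It follows that $m^*(\beta,p)\le\theta(p)$, which vanishes for $p<p_c$.
\end{proof}

\section{Open Problems}

Our constant grows like $e^{O(N^2)}$, while the infrared bound is linear in $N$. We also obtain no rate of decay for transverse correlations.

\begin{OP}
Does Theorem \ref{th.main} hold with $C(N,d)=C(d)N$? For nearest-neighbour couplings in $[\beta,2\beta]$, do the transverse correlations in the states of Corollary \ref{c.gibbs} decay like $|x-y|^{2-d}$?
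\end{OP}

For spins in $SU(3)$ with interaction $\mathrm{Re}\,\mathrm{Tr}(U_x^*U_y)$, the models obtained by conditioning on the orbits of a circle subgroup are in general frustrated, so our proof does not apply.

\begin{OP}
Prove the analogue of Theorem \ref{th.main} for spins with values in a compact Lie group.
\end{OP}

\appendix

\section{Proofs of the two facts on the $XY$ model}\label{a.XY}

Both arguments are known, from \cite{MMP} and from \cite{AMMSS,GS} respectively. We include them in the form used above.

\begin{proof}[Proof of Lemma \ref{l.MMP}]
Take an untwisted copy $\theta$ and an independent twisted copy $\theta'$. Substitute $\theta=u-v$ and $\theta'=u+v$. This map is a surjective homomorphism of the torus, so it preserves the uniform measure. Writing $\nabla f=f_y-f_x$, we have
\begin{align*}
\cos\nabla_e\theta+\cos(\nabla_e\theta'-\alpha_e)&=2\cos(\nabla_eu-\tfrac{\alpha_e}2)\cos(\nabla_ev-\tfrac{\alpha_e}2),\\
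\cos\nabla\theta-\cos(\nabla\theta'-\psi)&=2\sin(\nabla u-\tfrac\psi2)\sin(\nabla v-\tfrac\psi2).
\end{align*}
Expand the exponential. The difference of the two expectations becomes a sum, with nonnegative coefficients, of terms $\iint F(u)F(v)\,du\,dv\ge0$ with $F$ real.
\end{proof}

\begin{proof}[Proof of Lemma \ref{l.GS}]
The bound is trivial if $tb\le4$, so assume $tb>4$ and write $\rho=\rho(b)$. Let $(\theta_u)$ be i.i.d.\ uniform angles. Independently, let $(\xi_e)$ be i.i.d.\ with density proportional to $e^{b\cos\xi}$. Put $\alpha_e=\nabla_e\theta+\xi_e$ modulo $2\pi$. Given $\alpha$, the law of $\theta$ is the $XY$ model twisted by $\alpha$.

Let $\alpha(\gamma)$ be the signed sum of $\alpha$ along $\gamma$, let $|\gamma|$ be the number of edges of $\gamma$, and set
\[
U=U(\alpha):=\bE\big[\rho^{-|\gamma|}e^{-i\alpha(\gamma)}\big].
\]
Since $\alpha(\gamma)=\theta_y-\theta_x+\xi(\gamma)$, we have $\E[Ue^{i(\theta_y-\theta_x)}]=1$. Conditioning on $\alpha$ and using Lemma \ref{l.MMP},
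\[
1\le\E|U|\cdot\av{\cos(\theta_x-\theta_y)}^{XY}.
\]
In the expansion of $\E|U|^2$, an edge used by exactly one of $\gamma,\gamma'$ contributes a factor $1$. An edge used by both contributes a factor of modulus at most $\rho^{-2}$, and $\rho^{-2}\le e^{4/b}$ by \eqref{e.rho}. By Jensen's inequality,
\[
\E|U|^2\le\bE\big[e^{4I/b}\big]\le\bE\big[e^{tI}\big]^{4/(tb)}\le e^{4/(tb)}.
\]
Therefore $\av{\cos(\theta_x-\theta_y)}^{XY}\ge e^{-2/(tb)}\ge1-2/(tb)$.
\end{proof}

\end{document}
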